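\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\B{\mathcal B}
\def\X{\mathcal X}
\def\Y{\mathcal Y}
\def\eps{\varepsilon}
\def\px{\langle x\rangle}
\def\Im{\mathop{\rm Im}\nolimits}
\def\Re{\mathop{\rm Re}\nolimits}
\def\ad{\mathop{\rm ad}\nolimits}
\def\dive{\mathop{\rm div}\nolimits}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Th]{Remark}
\newtheorem{Ex}[Th]{Example}

\title[The exact condition on the imaginary part]{Schr\"odinger-type equations: the exact condition on the imaginary part of the first order term}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q41, 35S05, 35B45}
\keywords{Schr\"odinger-type equations, Takeuchi--Mizohata condition, well-posedness, Gevrey spaces, optimal control}

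\begin{document}

\begin{abstract}
We determine, in every dimension, which imaginary parts of the first order term of a Schr\"odinger-type equation make the Cauchy problem well posed for every choice of the other lower order coefficients. The coefficients are independent of time and bounded with all their derivatives; no decay is assumed. Well-posedness in $L^2$ holds if and only if the circulation of the imaginary part is uniformly bounded along the curves whose curvature does not exceed the reciprocal of their length. Well-posedness in $H^\infty$ holds if and only if this circulation grows at most logarithmically with the length. We also prove corresponding results in Gevrey and Gelfand-Shilov spaces. The change of variable which gives the energy estimate is obtained from an optimal control problem.
\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the Cauchy problem
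\begin{equation}\label{CP}
\begin{cases}Pu(t,x)=f(t,x),& (t,x)\in[0,T]\times\R^n,\\ u(0,x)=g(x),\end{cases}
\end{equation}
for the Schr\"odinger-type operator
\begin{equation}\label{P}
P=\partial_t-i\Delta+a(x)\cdot\nabla+b(x),\qquad a=\alpha+i\beta .
\end{equation}
Here $\alpha,\beta$ are real vector fields and $b$ is complex valued. All of them belong to the space $\B^\infty$ of smooth functions which are bounded with all their derivatives. The field $\alpha$ is a magnetic potential. The field $\beta$ amplifies a wave travelling along a curve $\Gamma$, roughly by the factor $\exp(\frac12\int_\Gamma\beta\cdot dx)$, and may destroy well-posedness.

The classical necessary conditions involve straight lines. Let $G_0(\lambda)$ be the supremum of $|\int_\Gamma\beta\cdot dx|$ over the segments of length at most $\lambda$. Mizohata \cite{M1,M2} and Ichinose \cite{I1} proved respectively that
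\begin{equation}\label{MI}
\begin{split}
&\text{if \eqref{CP} is well posed in $L^2$, then $G_0$ is bounded;}\\
&\text{if \eqref{CP} is well posed in $H^\infty$, then $G_0(\lambda)=O(\log\lambda)$.}
\end{split}
\end{equation}
For $n=1$ the converse statements hold \cite{M2,I2}. Takeuchi \cite{T} proposed the boundedness of $G_0$ as a sufficient condition in every dimension, but his argument was incomplete; see \cite{M2} and the account in \cite{C}. The weighted Fourier extension estimate which grew out of this question, the Mizohata--Takeuchi conjecture, was disproved by Cairo \cite{C}, and its local form in \cite{CFKOZZ}.

The sufficient conditions available for $n\ge2$ require more. Mizohata \cite{M2} assumed in addition that the derivatives of $a$ are integrable along lines; for $H^\infty$ see \cite{I2,Tar,Ba}. Doi \cite{D} and Kajitani and Baba \cite{KB} used instead the decay of $\beta$. By \cite{KB}, the bound $|\beta(x)|\le C\px^{-\sigma}$ gives well-posedness in $L^2$ for $\sigma>1$ and in $H^\infty$ for $\sigma=1$. For $0<\sigma<1$ and Gevrey coefficients, it gives well-posedness in the Gevrey classes of order $\theta<1/(1-\sigma)$, and Dreher \cite{Dr} showed that this threshold is sharp. Ascanelli and Cappiello \cite{AC} and Arias Junior \cite{Ar} studied the problem under the same decay of $\beta$ in spaces of Gelfand-Shilov type. To our knowledge, no condition on a general $\beta\in\B^\infty$ has been shown to be both necessary and sufficient when $n\ge2$.

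We give such a condition. By an \emph{arc} we mean a compact regular curve $\Gamma\subset\R^n$ of class $C^{1,1}$. We denote its length by $|\Gamma|$ and the essential supremum of its curvature by $\kappa(\Gamma)$, and we set
\begin{equation}\label{G}
G(\lambda)=\sup\Big\{\Big|\int_\Gamma\beta\cdot dx\Big|:\ |\Gamma|\le\lambda,\quad |\Gamma|\,\kappa(\Gamma)\le1\Big\}.
\end{equation}

To state the results we need some spaces. For $s_0>1$, let $\B^{s_0}$ be the class of functions with $\|\nabla^kf\|_\infty\le C^{k+1}k!^{s_0}$ for some $C$ and all $k$. For $\theta,s>1$ put
$$H_{\rho,\theta}=e^{-\rho\langle D\rangle^{1/\theta}}L^2,\qquad \mathcal H^\infty_\theta=\bigcup_{\rho>0}H_{\rho,\theta},\qquad \mathcal S^\theta_s=\bigcup_{\delta,\rho>0}e^{-\delta\px^{1/s}}H_{\rho,\theta}.$$
These unions are the usual Gevrey and Gelfand-Shilov spaces. We say that \eqref{CP} is \emph{solvable from $\X$ to $\Y$} if for all $g\in\X$ and $f\in C([0,T];\X)$ there is a unique solution $u\in C([0,T];\Y)$, and
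\begin{equation}\label{energy}
\|u(t)\|_\Y\le C\Big(\|g\|_\X+\int_0^t\|f(t')\|_\X\,dt'\Big),\qquad 0\le t\le T.
\end{equation}
\emph{Well-posedness} means that, for every $T>0$, this holds
\begin{itemize}
\item for $L^2$: with $\X=\Y=L^2$;
\item for $H^\infty$: with any given $\Y=H^m$, $m\ge0$, and some $\X=H^{m'}$;
\item for $\mathcal H^\infty_\theta$ and $\mathcal S^\theta_s$: with any given space $\X$ of the defining union and some space $\Y$ of the same union.
\end{itemize}
Our main result is the following.

\begin{Th}\label{main}
Let $n\ge1$ and let $\beta\in\B^\infty$ be a real vector field.
\begin{itemize}
\item[(i)] The problem \eqref{CP} is well posed in $L^2$ for all $a,b\in\B^\infty$ with $\Im a=\beta$ if and only if $G$ is bounded.
\item[(ii)] It is well posed in $H^\infty$ for all $a,b\in\B^\infty$ with $\Im a=\beta$ if and only if $G(\lambda)=O(\log\lambda)$ as $\lambda\to\infty$.
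\end{itemize}
\end{Th}

The same function governs the Gevrey theory.

\begin{Th}\label{main2}
Let $1<s_0<\theta$ and let $\beta\in\B^{s_0}$ be a real vector field.
\begin{itemize}
\item[(i)] If $G(\lambda)=o(\lambda^{1/\theta})$, then for all $a,b\in\B^{s_0}$ with $\Im a=\beta$ the problem \eqref{CP} is well posed in $\mathcal H_\theta^\infty$, and in $\mathcal S^\theta_s$ for every $s\ge\theta$.
\item[(ii)] Suppose that $G(\lambda)=O(\lambda^{1-\sigma})$ for some $\sigma\in(0,1)$ with $s_0<1/(1-\sigma)$. If \eqref{CP} is well posed in $\mathcal H_\theta^\infty$ for all $a,b\in\B^{s_0}$ with $\Im a=\beta$, then $G(\lambda)=o(\lambda^{1/\theta})$.
\end{itemize}
\end{Th}

\begin{Rem}
The arcs in \eqref{G} have a mechanical meaning. In unit time a particle with speed $\lambda$ covers a distance $\lambda$, and a bounded magnetic field can steer it along any curve of curvature $O(1/\lambda)$. For $n=1$ we have $G=G_0$, and we recover the criteria of Mizohata and Ichinose.
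\end{Rem}

\begin{Rem}
Theorem \ref{main} gives the weakest possible hypothesis on $\beta$ alone: every other sufficient condition which involves only $\beta$ implies it. The absolute value in \eqref{G} is outside the integral, so all cancellations are allowed, and neither $\beta$ nor its derivatives need to decay. The necessity concerns the whole class of operators with a given imaginary part; we do not claim that $G$ is bounded whenever one operator of the class is $L^2$ well posed. The preliminary assumption in Theorem \ref{main2}(ii) corresponds to the relation $s_0<1/(1-\sigma)$ between regularity and decay in \cite{AC,KB}.
\end{Rem}

As in \cite{M2,D,KB,AC}, the energy estimate comes from a change of variable $e^\Lambda$. In those works $\Lambda$ is given by explicit formulas, typically integrals along straight lines. Here it is built from the value function of a control problem, in which one collects as much circulation as possible with bounded acceleration. Regularizing a value function is a familiar step in converse Lyapunov theorems, cf.\ \cite{CLS}. Our difficulty is that the regularization produces an error at each of more than $\lambda^{1/2}$ time steps, whereas in $L^2$ the total error must be bounded. The key observation is that an arc can be deformed independently on disjoint pieces. Consequently the bound on the signed integrals \eqref{G} forces the \emph{absolute} summability of local fluxes of $d\beta$, and these fluxes dominate the errors. For the necessity we confine a Gaussian beam (cf.\ \cite{Ra}) in a magnetic waveguide and use the analytic dependence of the solution on the coefficients.

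In Section \ref{sec2} we state the facts on pseudodifferential operators that we need; their proofs are in the Appendix. Section \ref{sec3} contains the construction of the change of variable. The sufficiency is proved in Section \ref{sec4} and the necessity in Section \ref{sec5}. Section \ref{sec6} gives examples and lists the questions left open.

\section{Function spaces and operators with band-limited symbols}\label{sec2}

\subsection{Function spaces}
We write $\|\cdot\|$ for the norm of $L^2$ and for the operator norm on $L^2$. The \emph{spectrum} of a function is the support of its Fourier transform. We shall often use the interpolation inequality on a ball of radius $r$,
\begin{equation}\label{interp}
r^k\|\nabla^kF\|_\infty\le C_N\big(\|F\|_\infty+r^N\|\nabla^NF\|_\infty\big),\qquad 0\le k\le N.
\end{equation}

\begin{Lemma}\label{mult}
Let $f\in\B^{s_0}$ and $\theta>s_0$. Then multiplication by $f$ is bounded on $H_{\rho,\theta}$. For large $\lambda$ we have $f=f'+f''$, where $f'$ has spectrum in $\{|\xi|\le\lambda\}$ and multiplication by $f''$ has norm $O(e^{-c\lambda^{1/s_0}})$ on $H_{\rho,\theta}$, with $c>0$. The same holds for $f\in\B^\infty$ and $H^m$, with the bound $O(\lambda^{-\infty})$.
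\end{Lemma}

\subsection{Band-limited symbols}
We denote by $f^w$ the Weyl quantization of $f(x,\xi)$ and by $\#$ the Weyl product, and we put
$$\ad_fg=[f,g]=f\#g-g\#f,\qquad \{f,g\}=\partial_\xi f\cdot\partial_xg-\partial_xf\cdot\partial_\xi g.$$
If $f,g$ are real, so is $i[f,g]$. Moreover $i[|\xi|^2,g]=\{|\xi|^2,g\}$.

Let $\lambda$ be a large parameter, $\eps>0$, $\mu=\lambda^{3\eps}$ and $\lambda^{-1}\le\tau\le\mu^{-2}$. In the variables $Z=(\mu x,\mu\tau\xi)$ the calculus is semiclassical with parameter $h=\mu^2\tau\le1$. Let $\mathcal E_\tau$ be the class of bounded symbols whose spectrum with respect to $Z$ lies in a cube of fixed size centered at $0$. The size may increase from one line to the next, but only a fixed number of times. For $f,g\in\mathcal E_\tau$ we have
\begin{equation}\label{calc}
\begin{gathered}
\|f^w\|+\|\nabla_Zf\|_\infty\le C\|f\|_\infty,\qquad \|f\#g\|_\infty\le C\|f\|_\infty\|g\|_\infty,\\
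\|[f,g]\|_\infty+h^{-2}\|i[f,g]-\{f,g\}\|_\infty\le Ch\|\nabla_Zf\|_\infty\|\nabla_Zg\|_\infty .
\end{gathered}
\end{equation}
All the $Z$-derivatives of $f\in\mathcal E_\tau$ are controlled by $\|f\|_\infty$. Hence the Fefferman--Phong inequality (\cite{FP}, \cite[Section 18.6]{H}) takes the form
\begin{equation}\label{FP}
f\ge0\quad\Longrightarrow\quad f^w\ge-Ch^2\|f\|_\infty .
\end{equation}

To conjugate by exponentials we use a weighted form of Sj\"ostrand's algebra, cf.\ \cite{Sj,Gr}. Let $\nu=1/s_0$ and $0\le\rho\le2$. We define
$$\|f\|_\rho=\inf\sum_{k\in\Z^{2n}}e^{\rho|k|^\nu}\|f_k\|_\infty ,$$
where the infimum is over the representations $f=\sum_ke^{ik\cdot Z}f_k$ in which every $f_k$ has spectrum in $[-1,1]^{2n}$. Then $\|f^w\|\le C\|f\|_0$, and $\|f\|_2\le C\|f\|_\infty$ for $f\in\mathcal E_\tau$. Let $[X]_\nu$ denote the global H\"older seminorm of exponent $\nu$ in the variables $Z$.

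\begin{Prop}\label{conj}
There is $c>0$ such that, if $X\in\mathcal E_\tau$ and $h^\nu[X]_\nu\le c$, then
$$\sum_{j\ge0}\frac1{j!}\|\ad_X^jf\|_{\rho-1}\le2\|f\|_\rho,\qquad \rho=1,2 .$$
\end{Prop}

Fix a real even $\Psi\in C_c^\infty((-1,1)^{2n})$ equal to $1$ near $0$. We call $f^\flat=\Psi(D_Z)f$ the \emph{regularization of $f$ in $\mathcal E_\tau$}. A \emph{Gevrey symbol} is a family satisfying $|\nabla_x^j\nabla_\xi^kf|\le\lambda^{C-k}C^{j+k}(j!k!)^{s_0}$ for some $C$ and all $j,k$.

\begin{Lemma}\label{reg}
{\rm(i)} Suppose that $f=0$ for $|\xi|\ge2\lambda$ and $\nabla_Z^kf=O(\lambda^{C-\eps k})$ for all $k$. Then $\langle\xi\rangle\nabla_Z^k(f-f^\flat)=O(\lambda^{-\infty})$ for all $k$.

{\rm(ii)} If $f$ is a Gevrey symbol, then $\|f\|_2\le C_n\|f\|_\infty+O(\lambda^{-\infty})$.

{\rm(iii)} Let $\zeta_1,\zeta_2\in\B^{s_0}$ have compact support and let $f\in\B^\infty$. The Weyl symbol of $\zeta_1(D/\lambda)f(x)\zeta_2(D/\lambda)$ is bounded by $C\|f\|_\infty$ and differs from $(\zeta_1\zeta_2)(\xi/\lambda)f(x)$ by at most $C\lambda^{-1}\|\nabla f\|_\infty$. Its derivatives $\nabla_x^j\nabla_\xi^k$ are $O(\lambda^{-k})$, and it is a Gevrey symbol if $f\in\B^{s_0}$.
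\end{Lemma}

\section{Construction of the change of variable}\label{sec3}
If $Pu=0$, then $\frac d{dt}\|u\|^2=2\Re\langle\beta\cdot Du,u\rangle+O(\|u\|^2)$. To compensate the first term we look for a real symbol $\Lambda$ such that
$$\partial_t\Lambda+\{|\xi|^2+\alpha\cdot\xi,\Lambda\}+\beta\cdot\xi$$
has a good upper bound. We construct it near one large frequency at a time.

\subsection{Notation and assumptions}
We treat two cases together. In the \emph{Gevrey case}, $a,b$ range in a bounded subset of $\B^{s_0}$ and $0<\gamma<\nu=1/s_0$. In the \emph{smooth case}, they range in a bounded subset of $\B^\infty$ and we put $\gamma=0$, $s_0=2$, $\nu=1/2$. Let $R\ge1+\|a\|_{C^1}+\|b\|_\infty$.

In this and the next two sections, $C$ denotes constants depending only on $n,s_0,\gamma$. The constants in $O(\cdot)$ may also depend on the bounded set, on $R$, and on the order of the derivatives or the space under consideration. The parameter $\lambda$ is always sufficiently large. We set
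\begin{equation}\label{scales}
\begin{gathered}
\eps=\frac{\nu-\gamma}{200},\qquad \tau=\lambda^{-1/2-\eps},\qquad L=\lambda\tau,\qquad r=\lambda\tau^2=\lambda^{-2\eps},\\
M=\lambda^\eps L^\gamma,\qquad W=\lambda^\eps M=\lambda^{\gamma+2\eps}\tau^\gamma .
\end{gathered}
\end{equation}

Fix $\xi_0$ with $|\xi_0|=\lambda$, and let $B_k=\{|\xi-\xi_0|\le k\lambda/40\}$. Let $\chi_0,\psi$ be fixed $\B^{s_0}$ functions of $(\xi-\xi_0)/\lambda$ with values in $[0,1]$. We require that $\psi=1$ on $B_1$ and is supported in $B_2$, and that $\chi_0=1$ on $B_3$ and is supported in the interior of $B_4$. Put
$$\chi=\chi_0^2,\qquad p_1=\chi\,\alpha\cdot\xi,\qquad p=|\xi|^2+p_1,\qquad q=\chi\,\beta\cdot\xi .$$

Let $G(\ell,\lambda)$ be the supremum of $|\int_\Gamma\beta\cdot dx|$ over the arcs with $|\Gamma|\le\ell$ and $\kappa(\Gamma)\le1/\lambda$. It is subadditive and Lipschitz in $\ell$. From the definitions, and by cutting arcs into pieces, we get
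\begin{equation}\label{cut}
G(\lambda)=\sup_{\lambda'\le\lambda}G(\lambda',\lambda'),\qquad G(\ell,\lambda)\le(1+\ell/\lambda)\,G(\ell).
\end{equation}
We assume that $T\in[\tau,1]$ and $\Omega\ge1$ satisfy
\begin{equation}\label{H}
\begin{gathered}
\lambda^{\gamma-\eps}\le\Omega\le\lambda^{\gamma+\eps},\\
G(\ell,\lambda/K)\le K\min\{\Omega,\lambda^\eps\ell^\gamma\}\quad\text{for }1\le\ell\le\lambda T,\ 1\le K\le\lambda .
\end{gathered}\tag{H}
\end{equation}
In the smooth case \eqref{H} also includes a bound $\Omega\le N_0\log\lambda$. The constant $N_0$ affects only how large $\lambda$ has to be.

\subsection{Paths and their gains}
Let $K\ge1$ be independent of $\lambda$. A \emph{$K$-path} is a $C^{1,1}$ map $x(t)$ with $\lambda\le|\dot x|\le3\lambda$ and $|\ddot x|\le K\lambda$. Its \emph{jet} at time $t$ is $(x(t),\dot x(t))$, and its \emph{gain} is
$$I(x)=\frac12\int\beta(x(t))\cdot\dot x(t)\,dt .$$
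The curvature of a $K$-path is at most $K/\lambda$. Thus, by \eqref{H}, a $K$-path of duration at most $t$, where $\lambda^{-1}\le t\le3T$, satisfies
\begin{equation}\label{gain}
|I(x)|\le CK\min\{\Omega,\lambda^\eps(\lambda t)^\gamma\}.
\end{equation}
For $z=(x,v)$ we put
$$|z|_*=|x|/r+|v|/L,\qquad \nabla_*=(r\nabla_x,L\nabla_v),\qquad \Phi z=(x+\tau v,v).$$
We use the same norm and gradient in the variables $(x,\xi)$. Note that $|\Phi^{\pm1}z|_*\le2|z|_*$.

Two jets $(x,v)$ and $(x',v')$ are joined in time $t$ by a unique cubic polynomial. If $\bar v=(x'-x)/t$, its velocity at time $st$ is
\begin{equation}\label{cubic}
(1-4s+3s^2)v+(3s^2-2s)v'+6s(1-s)\bar v,\qquad 0\le s\le1 .
\end{equation}
The three coefficients have sum $1$, and the sum of their absolute values is at most $2$. The acceleration is at most $C(|v-\bar v|+|v'-\bar v|)/t$.

A \emph{broken $K$-path} is given by jets $z_j=(x_j,v_j)$ with $|v_j-2\xi_0|\le\lambda/3$, at consecutive times $t_j=j\tau\in[0,3T]$. Each step $[t_j,t_{j+1}]$ is of one of two kinds. A \emph{regular step} carries a $K$-path from $z_j$ to $z_{j+1}$. A \emph{jump} carries no path and has size $d_j=|z_{j+1}-\Phi z_j|_*\ge1$. The gain of a broken path is the sum of the gains of its regular steps.

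\begin{Lemma}\label{broken}
The gain of a broken $K$-path has absolute value at most
$$CK\Omega+CKM\log\lambda\sum_{\rm jumps}d_j^\gamma .$$
\end{Lemma}

\begin{proof}
We split the set of all steps into two consecutive blocks whose cardinalities differ by at most one, and repeat until we reach single steps. For a block $A$, let $|A|$ be the number of its steps, $I(A)$ its gain, and $d(A)$ the sum of the sizes of its jumps. Call $A$ \emph{bad} if $d(A)\ge|A|$, and \emph{good} otherwise. Each step lies in at most $C\log\lambda$ blocks and $0\le\gamma<1$, so
\begin{equation}\label{bad}
\sum_{A\ \rm bad}|A|^\gamma\le C\log\lambda\sum_{\rm jumps}d_j^\gamma .
\end{equation}

Let $A$ be good and let $A_1,A_2,\dots$ be its maximal bad sub-blocks. They contain all the jumps of $A$. The parent of $A_k$ is good, so $d(A_k)<3|A_k|$. On a regular step $|z_{j+1}-\Phi z_j|_*\le2K$, and therefore
$$\sum_{j\in A_k}|z_{j+1}-\Phi z_j|_*\le5K|A_k|.$$
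It follows that the velocities $v_j$ on $A_k$ differ from each other by at most $5KL|A_k|$. Also, the mean velocity $\bar v$ between the endpoints of $A_k$ is within $5KL$ of an average of these $v_j$. By \eqref{cubic}, the cubic which joins the end jets of $A_k$ is a $CK$-path.

If we replace each $A_k$ by this cubic, we obtain a $CK$-path on the whole of $A$. Applying \eqref{gain} to this path and to each cubic gives
\begin{equation}\label{goodblock}
\Big|I(A)-\sum_kI(A_k)\Big|\le CK\min\{\Omega,M|A|^\gamma\}+CKM\sum_k|A_k|^\gamma .
\end{equation}
Now start from the set of all steps, apply \eqref{goodblock} to good blocks, and split bad blocks into their two halves. A bad single step is a jump and has gain zero. Every good block that we meet, except possibly the first, is one of the halves of a bad block. Summing and using \eqref{bad} proves the lemma.
\end{proof}

\subsection{The control problem}
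The set $\R^n\times B_4$ is invariant under the Hamilton flow of $p$. On it, $\dot x=\partial_\xi p=2\xi+O(1)$ and $|\ddot x|\le K_0\lambda$ with $K_0=CR$. Thus the trajectories $x(t)$ are $K_0$-paths, and $|\dot x-2\xi_0|\le\lambda/5+O(1)$. From now on we fix
$$K=4K_0+4,\qquad \mathcal Z=\{(x,v):|v-2\xi_0|\le\lambda/4\}.$$
If $z,w\in\mathcal Z$ and $|w-\Phi z|_*<K$, then the cubic which joins $z$ to $w$ in time $\tau$ is a $C_0K$-path, where $C_0\ge1$ is an absolute constant. We denote its gain by $I(z,w)$.

For $z\in\mathcal Z$, consider the pairs of paths $y,y':[-\tau,\tau]\to\R^n$ with the following properties. Their acceleration is at most $C_0K\lambda$; they have the same initial jet and the same final jet; and the initial jet is within $|\cdot|_*$-distance $2$ of $\Phi^{-1}z$. We define the \emph{local flux}
$$\mathfrak m(z)=\sup_{y,y'}\big(I(y)-I(y')\big)\ge0 .$$
Adding an affine function of $t$ transforms the pairs associated with one point into those associated with another, so $\mathfrak m$ is lower semicontinuous. By \eqref{gain},
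\begin{equation}\label{local}
|I(z,w)|+\mathfrak m(z)\le CK\min\{\Omega,M\}\le W .
\end{equation}

For arbitrary $z,w\in\mathcal Z$ put $d=|w-\Phi z|_*$ and define the payoff
$$\mathcal P(z,w)=\begin{cases}I(z,w)+\mathfrak m(z)&\text{if }d<K,\\ -W(1+d)^\gamma&\text{if }d\ge K.\end{cases}$$
The term $\mathfrak m$ will pay for the regularization, and the second line will give a global H\"older estimate. Let $J=\lceil T/\tau\rceil+1$, so that $J\tau\le3T$. The value functions are
$$V_J=0,\qquad V_j(z)=\sup_{w\in\mathcal Z}\big(\mathcal P(z,w)+V_{j+1}(w)\big),\quad 0\le j<J .$$
By \eqref{local}, $\mathcal P(\cdot,w)$ is lower semicontinuous. Hence so is $V_j$, and in particular it is measurable.

\begin{Lemma}\label{value}
We have $|V_j|\le CR\Omega$ and $|V_j(z)-V_j(z')|\le O(W)(1+|z-z'|_*)^\gamma$.
\end{Lemma}

\begin{proof}
The number $V_j(z)$ is the supremum of $\sum_i\mathcal P(z_i,z_{i+1})$ over the sequences $z_j=z,z_{j+1},\dots,z_J$ in $\mathcal Z$. The choice $z_{i+1}=\Phi z_i$ gives $V_j\ge-C\Omega$.

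An arbitrary sequence defines a broken $C_0K$-path: the steps with $d<K$ carry cubics and the others are jumps. Put $\Sigma=K\Omega+KM\log\lambda\sum_{\rm jumps}d_i^\gamma$. Lemma \ref{broken} bounds the sum of the terms $I(z_i,z_{i+1})$ by $C\Sigma$. We claim that also
\begin{equation}\label{flux}
\sum_i\mathfrak m(z_i)\le C\Sigma .
\end{equation}
By \eqref{local}, we may discard the indices within distance two of a jump or of the ends of the sequence. We split the others into residue classes modulo $4$, and fix one class.

For each $i$ in this class, take any pair $y_i,y_i'$ as in the definition of $\mathfrak m(z_i)$, translated to $[t_{i-1},t_{i+1}]$. Its end jets are within $CK$ of $\Phi^{\pm1}z_i$, and $z_{i\pm2}$ are within $CK$ of $\Phi^{\pm2}z_i$. Hence the cubics which join $z_{i-2}$ to the initial jet, and the final jet to $z_{i+2}$, are $CK$-paths. The intervals $[t_{i-2},t_{i+2}]$ do not overlap. On each of them we insert these two cubics and, between them, either $y_i$ for all $i$ or $y_i'$ for all $i$. This produces two broken $CK$-paths which have the same jumps as the original one, and whose gains differ by $\sum_i(I(y_i)-I(y_i'))$. By Lemma \ref{broken} this sum is at most $C\Sigma$. Taking the supremum over all the pairs gives \eqref{flux}.

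The total payoff is therefore at most
$$CK\Omega+(CKM\log\lambda-W)\sum_{\rm jumps}d_i^\gamma\le CK\Omega\le CR\Omega .$$
Finally, \eqref{local} shows that $\mathcal P(z,w)=-W(1+d)^\gamma+O(W)$ for all $z,w$. Thus $|\mathcal P(z,w)-\mathcal P(z',w)|\le O(W)(1+|z-z'|_*)^\gamma$, and the same estimate passes to $V_j$.
\end{proof}

Let $\varkappa$ be a smooth probability density supported in $\{|w|_*\le1\}$, obtained by rescaling a fixed one. For $0\le j<J$ and $z=(x,v)$ with $|v-2\xi_0|\le2\lambda/9$, we set
$$\widetilde V_j(z)=\int\big(I(z,w)+V_{j+1}(w)\big)\,\varkappa(w-\Phi z)\,dw .$$

\begin{Lemma}\label{super}
We have $\nabla_*^k\widetilde V_j=O(W)$ for $k\ge1$. Let $x(t)$ be a trajectory of $p$ in $\R^n\times B_4$ of duration $\tau$, with initial jet $z$ and final jet $z'$. Then
\begin{equation}\label{step}
\widetilde V_j(z)\ge I(x)+\widetilde V_{j+1}(z'),\qquad 0\le j\le J-2 .
\end{equation}
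\end{Lemma}

\begin{proof}
In the variables $(x,\tau v)$, the operator $\nabla_*$ is $r$ times the ordinary gradient. In these variables all the derivatives of $I(z,w)$ are $O(L)$, while $I(z,w)=O(M)$. Taking $N$ in \eqref{interp} so large that $r^NL\le1$, we get $\nabla_*^kI(z,w)=O(M)$. Moreover, the oscillation of $V_{j+1}$ on the support of $\varkappa(\cdot-\Phi z)$ is $O(W)$. This proves the first assertion.

Let $|w-\Phi z|_*\le1$ and $|w'-\Phi z'|_*\le1$. Since $|z'-\Phi z|_*\le2K_0$, we have $|w'-\Phi w|_*\le4K_0+3<K$. Hence
$$V_{j+1}(w)\ge I(w,w')+\mathfrak m(w)+V_{j+2}(w').$$
Consider two paths from $z$ to $w'$. The first is $x$ followed by the cubic from $z'$ to $w'$. The second consists of the cubics from $z$ to $w$ and from $w$ to $w'$. They form one of the pairs which define $\mathfrak m(w)$, so
$$I(x)+I(z',w')\le I(z,w)+I(w,w')+\mathfrak m(w).$$
The two inequalities give
$$I(z,w)+V_{j+1}(w)\ge I(x)+I(z',w')+V_{j+2}(w').$$
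Averaging in $w$ and $w'$ yields \eqref{step}.
\end{proof}

\subsection{The symbol $\Lambda$}

\begin{Prop}\label{weight}
Assume \eqref{H}. There is a real function $\Lambda_0$ on $[0,T]\times\R^n\times B_4$, continuous and piecewise $C^1$ in $t$ and smooth in $(x,\xi)$, with $|\Lambda_0|\le CR\Omega$ and with the following property. For $0\le\Theta\le\lambda^{\gamma+2\eps}$ put
$$\Lambda=\chi\Lambda_0-\Theta\psi,\qquad F=\partial_t\Lambda+\{p,\Lambda\}+q .$$
Then, for $k\ge1$ and $z,z'\in\R^{2n}$,
\begin{gather}
\nabla_*^k\Lambda=O(W),\qquad|\Lambda(t,z)-\Lambda(t,z')|\le O(W)(1+|z-z'|_*)^\gamma,\label{L1}\\
F\le CR(R\Omega+\Theta),\qquad F=O(\lambda^{\gamma+2\eps}/\tau),\qquad\nabla_*^kF=O(W/\tau).\label{L2}
\end{gather}
\end{Prop}

\begin{proof}
Let $t\in[t_j,t_{j+1}]$ with $j\le J-2$. Let $x(\cdot)$ be the trajectory of $p$ which passes through $(x,\xi)$ at time $t$, and let $z(\cdot)$ be its jet. Put
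$$\Lambda^+=\widetilde V_j(z(t_j))-I(x|_{[t_j,t]}),\qquad \Lambda^-=\widetilde V_{j+1}(z(t_{j+1}))+I(x|_{[t,t_{j+1}]}),$$
$$\Lambda_0=\frac{t_{j+1}-t}\tau\,\Lambda^++\frac{t-t_j}\tau\,\Lambda^- .$$
Then $\Lambda_0$ is continuous at the times $t_j$, and $|\Lambda^\pm|\le CR\Omega$. Along the flow, both $\Lambda^\pm$ have derivative $-\frac12\beta\cdot\partial_\xi p$. Therefore
\begin{equation}\label{Fformula}
F=-\chi\,\frac{\Lambda^+-\Lambda^-}\tau+\Lambda_0\{p,\chi\}-\Theta\{p,\psi\}-\frac12\chi\,\beta\cdot\partial_\xi p_1 .
\end{equation}
By \eqref{step} we have $\Lambda^+\ge\Lambda^-$. The two brackets are bounded by $CR$ and the last term by $CR^2$. This proves the first two assertions of \eqref{L2}.

In the variables $x$, $\eta=\tau\xi$ and $t/\tau$, Hamilton's equations read
$$x'=2\eta+\tau\partial_\xi p_1,\qquad \eta'=-\tau^2\partial_xp_1 .$$
Since $\lambda\tau^2\le1\le\lambda\tau$, the derivatives of positive order of the right-hand sides are bounded. Hence, for times differing from $t$ by at most $\tau$, the derivatives of positive order of $(x(\cdot),\tau\dot x(\cdot))$ with respect to $(x,\eta)$ are bounded. The gains in $\Lambda^\pm$ are thus $O(M)$ with derivatives $O(L)$, and by \eqref{interp} their $\nabla_*$-derivatives are $O(M)$. Lemmas \ref{value} and \ref{super} now show that $\Lambda^\pm$ satisfy \eqref{L1} on $\R^n\times B_4$.

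The cut-off functions satisfy $\nabla_*^k\chi=O(\tau)$ for $k\ge1$, and
$$|\chi(z)-\chi(z')|\le C\min\{1,\tau|z-z'|_*\}\le C\tau^\gamma|z-z'|_*^\gamma .$$
The same holds for $\psi$. Since $(\Omega+\Theta)\tau^\gamma\le2W$, we obtain \eqref{L1}, and the last assertion of \eqref{L2} follows from \eqref{Fformula}.
\end{proof}

\section{The proof of the sufficiency}\label{sec4}
We keep the notation of Section \ref{sec3} and consider first the localized evolution
\begin{equation}\label{U}
U(t)=e^{t\mathcal L},\qquad\mathcal L=i\Delta-\chi_0(D)(a\cdot\nabla+b)\chi_0(D).
\end{equation}
It is well defined because $\mathcal L-i\Delta$ is bounded on $L^2$.

\begin{Prop}\label{core}
There is $c_0\in(0,1/200]$, depending only on $n,s_0,\gamma$, with the following property. If \eqref{H} holds and $T\le c_0/R$, then
\begin{equation}\label{coreest}
\|U(t)\|\le e^{CR\Omega},\qquad0\le t\le T.
\end{equation}
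If $g$ has spectrum in $B_1$, then $u(t)=U(t)g$ has spectrum in $B_4$, and
\begin{equation}\label{error}
\|Pu(t)\|_\X\le O(\lambda^{-\infty})\|g\|,\qquad0\le t\le T.
\end{equation}
Here $\X$ is any $H^m$ in the smooth case, and any $H_{\rho,\theta}$ with $1/\theta\le\gamma$ in the Gevrey case.
\end{Prop}

\begin{proof}
\textbf{Step 1. Regularization.} By Lemma \ref{reg}(iii), the Weyl symbol of $\mathcal L$ is $-ip+q+c$ with $|c|\le CR$. The symbol $c$ vanishes for $\xi\notin B_4$, because $B_4$ is convex.

Before using $\Lambda$ we have to reduce the size of $q$. Put $\tau_1=\lambda^{-7/8}$ and
$$\phi(x,\xi)=\frac{\chi(\xi)}{\tau_1}\int_0^{\tau_1}\!\!\int_0^t\beta(x+2s\xi)\cdot\xi\,ds\,dt .$$
Then
$$q+\{|\xi|^2,\phi\}=\frac{\chi(\xi)}{\tau_1}\int_0^{\tau_1}\beta(x+2t\xi)\cdot\xi\,dt .$$
By \eqref{gain} for straight paths,
\begin{equation}\label{phi}
|\phi|\le C\min\{\Omega,M,\lambda^{1/8}\},\qquad q+\{|\xi|^2,\phi\}=O(\lambda^{1-(1-\gamma)/8+\eps}).
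\end{equation}
All the derivatives of $\phi$ with respect to $(x,\tau_1\xi)$ are $O(\lambda^{1/8})$.

We replace $\phi,p_1,q$ by their regularizations in $\mathcal E_{\tau_1}\subset\mathcal E_\tau$, and $\chi\Lambda_0,\psi$ by their regularizations in $\mathcal E_\tau$. We keep the same letters, and define $p,\Lambda,F$ by the same formulas as before. Lemma \ref{reg}(i) applies to all these symbols and to $\partial_t\Lambda=F-\{p,\Lambda\}-q$; for $\Lambda$ we use that $\nabla_Z=\lambda^{-\eps}\nabla_*$ in $\mathcal E_\tau$. Hence \eqref{L1}, \eqref{L2} and \eqref{phi} remain true, and now $F\in\mathcal E_\tau$.

From here on the norms $\|\cdot\|_\rho$ and $[\,\cdot\,]_\nu$ refer to $\mathcal E_\tau$. In the Gevrey case we include in $c$ the errors made in $p_1$ and $q$. Then $\|c\|_2\le CR$ by Lemma \ref{reg}(ii). In the smooth case we drop these errors and replace $c$ by $c^\flat$, so that again $\|c\|_2\le CR$. This changes $\mathcal L$ by an operator of norm $O(\lambda^{-\infty})$, which we restore in Step 4.

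The semiclassical parameters of $\mathcal E_\tau$ and $\mathcal E_{\tau_1}$ are $h=\lambda^{-1/2+5\eps}$ and $h_1=\lambda^{-7/8+6\eps}$. Since $W\le\lambda^{\gamma/2+2\eps}$,
\begin{equation}\label{small}
hW\le\lambda^{(\gamma-1)/2+7\eps},\qquad h^\nu W\le\lambda^{(\gamma-\nu)/2+7\eps}\to0 .
\end{equation}
The symbols $\Lambda$, $\Theta\psi$ and $\phi$ have $Z$-gradient and seminorm $[\,\cdot\,]_\nu$ of size $O(W)$. So Proposition \ref{conj} applies to them and to their differences.

\smallskip
\textbf{Step 2. Two conjugations.} Let $X(t)\in\mathcal E_\tau$ be real, with $\partial_tX$ and $\{|\xi|^2,X\}$ bounded. Then $e^{\pm X^w}$ preserve $H^2$. If $\partial_tu=(-ip+f)^wu$, then $e^{X^w}u$ solves the equation whose generator has symbol
\begin{equation}\label{lie}
-ip+\sum_{j\ge0}\ad_X^j\Big(\frac{\partial_tX+i[p,X]}{(j+1)!}+\frac f{j!}\Big).
\end{equation}
By Proposition \ref{conj}, for $f'\in\mathcal E_\tau$ and $k=0,1,2$ we have
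\begin{equation}\label{tail}
\sum_{j\ge k}\frac1{j!}\|\ad_X^jf'\|_1\le C\|\ad_X^kf'\|_\infty .
\end{equation}

We first take $X=\phi$ and $f=q+c$. The symbols $q$ and $i[p,\phi]$ are $O(\lambda)$ and belong to $\mathcal E_{\tau_1}$. On this class $\ad_\phi$ gains a factor $O(h_1\lambda^{1/8})=O(\lambda^{-3/4+6\eps})$, by \eqref{calc}. So their contribution to the terms $j\ge2$ of \eqref{lie} is $o(1)$, and also $i[p,\phi]-\{p,\phi\}=o(1)$. The new symbol is therefore $-ip+q_1+ip_2+c_1$, where
$$q_1=q+\{p,\phi\},\qquad ip_2=\big[\phi,\,q+\tfrac i2[p,\phi]\big],\qquad\|c_1\|_1\le CR .$$
Here $q_1$ and $p_2$ are real, and by \eqref{phi} and \eqref{calc}
\begin{equation}\label{q1}
q_1=O(\lambda^{1-(1-\gamma)/8+\eps}),\qquad p_2=O(\lambda^{1/4+6\eps}).
\end{equation}

Next we take $X=\Lambda-\phi$ and $f=q_1+ip_2+c_1$. By \eqref{calc},
$$\partial_tX+i[p,X]=F-q_1+O(h^3\lambda W).$$
Hence \eqref{lie} equals
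\begin{equation}\label{final}
-ip+ip_2+\tfrac12[X,F+q_1]+F+c_2 .
\end{equation}
We estimate $c_2$ by \eqref{tail}, \eqref{calc}, \eqref{q1} and \eqref{L2}. Since $W/\tau\le\lambda^{1-(1-\gamma)/8+\eps}$, we get
$$\|c_2\|_0\le CR+O\big(h^3\lambda W+hW\lambda^{1/4+6\eps}+(hW)^2\lambda^{1-(1-\gamma)/8+\eps}\big).$$
The three terms in parentheses are bounded by the powers of $\lambda$ with exponents
$$\frac\gamma2-\frac12+17\eps,\qquad\frac\gamma2-\frac14+13\eps,\qquad\gamma-\frac{1-\gamma}8+15\eps .$$
All of these are smaller than $\gamma-\eps$. Thus $\|c_2^w\|\le CR+\Omega$.

\smallskip
\textbf{Step 3. The energy estimate.} The first three terms of \eqref{final} are purely imaginary. By \eqref{FP} and \eqref{L2},
$$F^w\le CR(R\Omega+\Theta)+O(h^2\lambda^{\gamma+2\eps}/\tau),$$
and the last term is $O(\lambda^{\gamma-1/2+13\eps})=o(\Omega)$. So $v=e^{X^w}e^{\phi^w}u$ satisfies $\frac d{dt}\|v\|^2\le CR(R\Omega+\Theta)\|v\|^2$. If $c_0$ is small enough and $t\le T\le c_0/R$, then
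\begin{equation}\label{ven}
\|v(t)\|\le e^{(R\Omega+\Theta)/2}\|v(0)\| .
\end{equation}
For $\Theta=0$ we have $\|X^w\|+\|\phi^w\|\le CR\Omega$, and \eqref{coreest} follows.

Now take $\Theta=\lambda^{\gamma+2\eps}$ and write $X=Y+X_0$, where $Y=-\Theta\psi$ and $\|X_0\|_\infty\le CR\Omega$. Proposition \ref{conj} gives
$$\|e^{sY^w}f^we^{-sY^w}\|\le CR\Omega\qquad\text{for }f=X_0,\ \phi\text{ and }0\le s\le1 .$$
Hence $\|e^{Y^w}e^{\pm\phi^w}e^{-Y^w}\|\le e^{CR\Omega}$. Applying Gronwall's lemma in $s$ to $e^{sX^w}e^{-sY^w}$ and to its inverse, we see that they too have norm at most $e^{CR\Omega}$. Therefore \eqref{ven} implies
$$\|e^{Y^w}u(t)\|\le e^{CR\Omega+\Theta/2}\|e^{Y^w}g\| .$$
The operator $Y^w$ is a Fourier multiplier, equal to $-\Theta+o(1)$ on $B_1$ and to $o(1)$ outside $B_2$. Since $\Omega=o(\Theta)$, for $g$ with spectrum in $B_1$ we get
\begin{equation}\label{leak}
\|(1-\mathbf 1_{B_2}(D))u(t)\|\le e^{-\Theta/4}\|g\| .
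\end{equation}

\textbf{Step 4. Conclusion.} In the smooth case $e^{CR\Omega}$ is bounded by a power of $\lambda$. Duhamel's formula then gives \eqref{coreest} for the original $\mathcal L$, and \eqref{leak} with $O(\lambda^{-\infty})$ in place of $e^{-\Theta/4}$.

By \eqref{U}, the spectrum of $u(t)$ stays in $B_4$, and
$$Pu=\big(\mathcal Q-\chi_0(D)\mathcal Q\chi_0(D)\big)u,\qquad\mathcal Q=a\cdot\nabla+b .$$
On $B_4$ the weight which defines $\X$ is polynomially bounded in the smooth case, and is $e^{O(\lambda^\gamma)}$ in the Gevrey case. So the part of $u$ with spectrum outside $B_2$ is negligible, by \eqref{leak} and Lemma \ref{mult}. The other part contributes $(1-\chi_0(D))\mathcal Q\mathbf 1_{B_2}(D)u$. Here the frequencies of the coefficients of size at most $\lambda/40$ give zero. Lemma \ref{mult} and \eqref{coreest} now give \eqref{error}; in the Gevrey case we use $\gamma+\eps<\nu$.
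\end{proof}

\begin{proof}[Proof of the sufficiency in Theorem \ref{main}, and of Theorem \ref{main2}{\rm(i)}]
In the Gevrey case we take $\gamma=1/\theta$. By \eqref{cut}, condition \eqref{H} holds for all large $\lambda$ with
$$T=T_0:=c_0/R,\qquad\Omega=2G(\lambda)+1+\lambda^{\gamma-\eps}.$$
We partition the frequency space into a bounded set $E_0$ and sets $E_k$, $k\ge1$. Each $E_k$ lies in the ball $B_1$ associated with some large frequency $\xi_k$, and each dyadic shell contains a bounded number of the $\xi_k$. Let $U_k$ be the corresponding evolutions \eqref{U}, and put
$$E(t)=\mathbf 1_{E_0}(D)+\sum_{k\ge1}U_k(t)\mathbf 1_{E_k}(D),\qquad0\le t\le T_0 .$$
Then $E(0)$ is the identity. The associated balls $B_4$ have bounded overlap. Thus \eqref{coreest} shows that $E(t)$ is a strongly continuous family of bounded operators
\begin{itemize}
\item on $L^2$, if $G$ is bounded;
\item from $H^{m+m_0}$ to $H^m$, for some $m_0$ and all $m$, if $G(\lambda)=O(\log\lambda)$;
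\item from $H_{\rho,\theta}$ to $H_{\rho/2,\theta}$, if
\begin{equation}\label{quant}
\limsup_{\lambda\to\infty}\lambda^{-1/\theta}G(\lambda)\le\rho/(CR).
\end{equation}
\end{itemize}
Let $\X$ be the domain space in this list. By \eqref{error}, $\mathcal R(t)=PE(t)$ is a strongly continuous family of bounded operators from $L^2$ to $\X$. Hence the Volterra equation
$$w(t)+\int_0^t\mathcal R(t-t')w(t')\,dt'=f(t)-\mathcal R(t)g$$
can be solved by iteration in $C([0,T_0];\X)$. The function
$$u(t)=E(t)g+\int_0^tE(t-t')w(t')\,dt'$$
solves \eqref{CP} on $[0,T_0]$ and satisfies \eqref{energy}. Any $T$ is reached in finitely many such steps.

After reversing time, the transpose of $P$ has the form \eqref{P} with $-a$ in place of $a$, and so it has the same function $G$. By what we have proved, it has solutions in $C([0,T];H^2)$ for all data with compact spectrum. Pairing with these solutions gives uniqueness in $C([0,T];L^2)$.

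For $\mathcal S^\theta_s$ we conjugate as in \cite{Ar}. The operator $e^{\delta\px^{1/s}}Pe^{-\delta\px^{1/s}}$ has the form \eqref{P}, with coefficients in $\B^{s_0}$ and with $\beta$ replaced by $\beta+2\delta\nabla\px^{1/s}$. This increases $G(\lambda)$ by at most $2\delta\lambda^{1/s}$, and one value of $R$ serves for all $\delta\le1$. If $s\ge\theta$ and $\delta$ is small, then \eqref{quant} holds for the finitely many values of $\rho$ needed to reach the time $T$. By Lemma \ref{mult}, decreasing $\delta$ enlarges the space of the data, so the proof is complete.
\end{proof}

\section{The proof of the necessity}\label{sec5}
In this section we always take $b=\frac12\dive a$, and we write $P_a$ for the operator \eqref{P}. Thus $a\cdot\nabla+b=i(a\cdot\xi)^w$. For a real field $\alpha$ and $z=z_1+iz_2\in\mathbb C$, let $U_z(t)$ be the evolution \eqref{U} with $a=\alpha+z\beta$. It is entire in $z$ and unitary for real $z$. Put
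$$Q=\chi_0(D)(\beta\cdot\xi)^w\chi_0(D),\qquad S(t)=\int_0^tU_0(t')^*QU_0(t')\,dt' .$$
If $\|g\|=1$, the function $\log\|U_z(t)g\|$ is subharmonic and vanishes on the real axis. By Duhamel's formula,
\begin{equation}\label{deriv}
\partial_{z_2}\log\|U_z(t)g\|\,\big|_{z=0}=\langle S(t)g,g\rangle .
\end{equation}
Suppose that $\beta$ satisfies \eqref{H} with $T\le c_0/R$, and that $R$ is a bound as in Section \ref{sec3} for all $|z|\le1$. By \eqref{coreest}, our subharmonic function is at most $CR\Omega$ on the unit disc. The maximum principle on the two half-discs gives $\log\|U_{iz_2}(t)g\|\le CR\Omega|z_2|$. Hence
\begin{equation}\label{S}
\|S(t)\|\le CR\Omega,\qquad0\le t\le T .
\end{equation}

\subsection{A magnetic waveguide}

\begin{Lemma}\label{beam}
There is $C_*$, depending only on $n$ and $s_0$, with the following property. Under the assumptions just made, let $\Gamma$ be an arc with $|\Gamma|\le\lambda T$ and $\kappa(\Gamma)\le1/\lambda$. Then there are a frequency $\xi_0$ and a real field $\alpha_\Gamma$, supported within distance $2$ of $\Gamma$, which satisfies
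\begin{equation}\label{Cstar}
\|\nabla^k\alpha_\Gamma\|_\infty\le C_*^{k+1}k!^{s_0},\qquad k\ge0 ,
\end{equation}
and for which the following holds. If $\alpha=\alpha_\Gamma$ within distance $2$ of $\Gamma$, then for some $t\le T$ and some unit vector $g$ with spectrum in $B_1$,
$$\langle S(t)g,g\rangle\ge\frac12\int_\Gamma\beta\cdot dx-O\big(\Omega^{1/2}+\lambda^{-1/8}\Omega\big).$$
\end{Lemma}

\begin{proof}
We extend the arclength parametrization of $\Gamma$ by tangent rays and convolve it with a fixed even, compactly supported probability density of class $\B^{s_0}$. The curve and its tangent move by $O(1/\lambda)$, so the circulation changes by $O(1)$. We denote the new arc, parametrized by arclength, by $\Gamma(s)$, $0\le s\le\ell$. Put $\ell_0=\Omega^{1/2}$. If $\ell\le\ell_0+2$, we may take $t=0$. So assume that $\ell>\ell_0+2$.

Let $\mathbf t=\Gamma'$, and let $e_1,\dots,e_{n-1}$ be a parallel orthonormal normal frame, so that $e_j'=-\kappa_j\mathbf t$. The tangent turns by less than $1/100$. Hence $x=\Gamma(s)+\sum y_je_j(s)$ defines coordinates for $|y|\le1$; for $n=1$ the variable $y$ is absent. In these coordinates the metric is $\mathfrak h^2ds^2+dy^2$, with $\mathfrak h=1-\sum\kappa_jy_j$. Gevrey classes are stable, with uniform bounds, under composition, inversion and solution of ordinary differential equations \cite{K1,K2}. So the functions $\lambda\kappa_j$, and the first derivatives of the change of coordinates and of its inverse, are uniformly bounded in $\B^{s_0}$.

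We take $\xi_0=\lambda\mathbf t(0)$ and
$$\alpha_\Gamma=\zeta\,\mathfrak a\,\mathbf t(s),\qquad\mathfrak a=\lambda(\mathfrak h-\mathfrak h^{-1})+\mathfrak h|y|^2 .$$
Here $\zeta$ is a Gevrey cut-off function supported in $[0,\ell]\times\{|y|\le1\}$ and equal to $1$ on $[1,\ell-1]\times\{|y|\le1/2\}$. Then \eqref{Cstar} holds.

Let $\varphi(s)=\ell_0^{-1/2}\varphi_0((s-1)/\ell_0)$, where $\varphi_0\in C_c^\infty(0,1)$ is real with norm $1$. Let $e(y)$ be the Gaussian $e^{-\lambda^{1/2}|y|^2/2}$, multiplied by a fixed even cut-off function supported in $\{|y|\le1/2\}$ and equal to $1$ near $0$, and then normalized in $L^2(dy)$. Define $t\le T$ by $2\lambda t=\ell-\ell_0-2$. For $0\le t'\le t$ we put
$$\tilde u=e^{i\lambda s-iEt'}w,\qquad w=\varphi(s-2\lambda t')\,e(y),\qquad E=\lambda^2+(n-1)\lambda^{1/2}.$$
Then $\|\tilde u(t')\|=1$. Since $\Delta=(\mathfrak h^{-1}\partial_s)^2+\Delta_y-\mathfrak h^{-1}\sum\kappa_j\partial_{y_j}$, we find
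\begin{align*}
e^{-i\lambda s+iEt'}P_\alpha\tilde u={}&\partial_{t'}w+(2\lambda\mathfrak h^{-2}+\mathfrak a\mathfrak h^{-1})\,\partial_sw+\mathfrak h^{-1}\partial_s\big(\lambda\mathfrak h^{-1}+\tfrac12\mathfrak a\big)\,w\\
&+i(\lambda^2\mathfrak h^{-2}+\lambda\mathfrak a\mathfrak h^{-1}-E)\,w-i\Delta w .
\end{align*}
In the first line, the coefficient of $\partial_sw$ is $2\lambda+O(|y|)$ and that of $w$ is $O(|y|)$. In the second line, $\lambda^2\mathfrak h^{-2}+\lambda\mathfrak a\mathfrak h^{-1}=\lambda^2+\lambda|y|^2$. The Gaussian is an eigenfunction of $-\Delta_y+\lambda|y|^2$ with eigenvalue $(n-1)\lambda^{1/2}$. Therefore
$$\|P_\alpha\tilde u\|=O(\lambda^{-1/4}+\ell_0^{-2}).$$

On the support of $\tilde u$ we have $|\lambda\nabla s-\xi_0|\le\lambda/80$, and each derivative of $w$ costs at most $O(\lambda^{1/4})$. By integration by parts, $\tilde u$ has spectrum in $B_1$ up to an error $O(\lambda^{-\infty})$ in every Sobolev norm. So the factors $\chi_0(D)$ can be ignored, and $g(t')=U_0(t')^*\tilde u(t')$ satisfies $\|g'\|=O(\lambda^{-1/4}+\Omega^{-1})$. We integrate $\langle S'(t')g(t'),g(t')\rangle$ by parts and use \eqref{S}. This gives
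\begin{equation}\label{compare}
\langle S(t)g(0),g(0)\rangle=\int_0^t\langle(\beta\cdot\xi)^w\tilde u,\tilde u\rangle\,dt'+O(1+\lambda^{-1/4}\Omega).
\end{equation}

The function $w$ is real and $\nabla s=\mathfrak h^{-1}\mathbf t$. So the integrand in \eqref{compare} equals $\lambda\iint(\beta\cdot\mathbf t)\,w^2\,ds\,dy$, and the integral equals
$$\frac12\iint\Pi(s',y)\,\varphi(s')^2e(y)^2\,ds'\,dy+O(1),\qquad\Pi(s',y)=\int_{s'}^{s'+2\lambda t}(\beta\cdot\mathbf t)\,\mathfrak h\,ds .$$
For $|y|\le1$, the number $\Pi(s',y)$ is the circulation along a curve parallel to $\Gamma$, with curvature at most $2/\lambda$ and length at most $2\lambda T$. So $\Pi=O(\Omega)$ by \eqref{H}. All its $y$-derivatives are $O(\lambda)$, and \eqref{interp} on balls of radius $\lambda^{-1/8}$ gives $\nabla_y\Pi=O(\lambda^{1/8}\Omega)$ for $|y|\le1/2$. Moreover,
$$\int|y|\,e(y)^2dy=O(\lambda^{-1/4}),\qquad\Pi(s',0)=\int_\Gamma\beta\cdot dx+O(\ell_0)\quad\text{on the support of }\varphi .$$
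The lemma follows, with $g$ the normalization of $\mathbf 1_{B_1}(D)g(0)$.
\end{proof}

\subsection{Choice of the frequencies}
From now on we argue by contradiction. We assume that \eqref{CP} is well posed for all the coefficients with $\Im a=\beta$, and that the condition on $G$ in Theorem \ref{main}(i), Theorem \ref{main}(ii) or Theorem \ref{main2}(ii) fails. In these three cases we put, respectively,
$$\omega(\lambda)=1,\qquad\omega(\lambda)=\log(2+\lambda),\qquad\omega(\lambda)=\lambda^{1/\theta}.$$
In the Gevrey case we take $\gamma=\limsup_{\lambda\to\infty}\log G(\lambda)/\log\lambda$. Our assumptions give $1/\theta\le\gamma<1/s_0$.

\begin{Lemma}\label{select}
In the smooth case, let $N$ be any sufficiently large number. In the Gevrey case, let $N>0$ be a suitable number depending only on $\beta$ and $\theta$. Then for every $R\ge1$ there are arbitrarily large $\lambda$, numbers $T\le c_0/R$ and $\Omega\ge N\omega(\lambda)$ which satisfy \eqref{H}, and arcs $\Gamma$ with
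\begin{equation}\label{arc}
|\Gamma|\le\lambda T,\qquad\kappa(\Gamma)\le\frac1\lambda,\qquad\int_\Gamma\beta\cdot dx\ge\frac{c_0\Omega}{10R}.
\end{equation}
\end{Lemma}

\begin{proof}
\emph{The Gevrey case.} Whether $\gamma>1/\theta$ or $\gamma=1/\theta$, there are $N>0$ and arbitrarily large $\lambda'$ with $G(\lambda')\ge\max\{\lambda'^{\gamma-\eps},N\lambda'^{1/\theta}\}$. By \eqref{cut} we can choose $\lambda\le\lambda'$ with $G(\lambda,\lambda)\ge G(\lambda')/2$, and then $\lambda\to\infty$ with $\lambda'$. Put $\Omega=2G(\lambda')$ and $T=c_0/R$. Then $2G(\lambda)\le\Omega\le4G(\lambda)$, and \eqref{H} follows from \eqref{cut} and the definition of $\gamma$. Take an arc with length at most $\lambda$, curvature at most $1/\lambda$ and circulation at least $\Omega/5$. If we cut it into $\lceil1/T\rceil$ equal pieces, one of them satisfies \eqref{arc}.

\emph{The smooth case.} We first show that
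\begin{equation}\label{short}
G(L,\lambda)\le N_1\,\omega(\lambda)
\end{equation}
for large $\lambda$, with $N_1$ depending only on $\beta$. By \eqref{MI}, $G_0(\lambda)=O(\omega(\lambda))$. (Our hypothesis gives well-posedness in both time directions, since $u(t)\mapsto\bar u(-t)$ replaces $a$ by $-\bar a$.) In suitable orthonormal coordinates, an arc with length at most $L$ and curvature at most $1/\lambda$ is a graph $x'=f(x_1)$, $0\le x_1\le\ell\le L$, with $\int|f'|\le Cr$. Put $\Pi(x_1,x')=\int_0^{x_1}\beta_1(s,x')\,ds$. Then $\Pi=O(\omega(\lambda))$ and all its $x'$-derivatives are $O(L)$. So $\nabla_{x'}\Pi=O(\omega(\lambda)/r)$ by \eqref{interp}. Writing $\beta=(\beta_1,\beta')$, the circulation is
$$\Pi(\ell,f(\ell))+\int_0^\ell(\beta'-\nabla_{x'}\Pi)\cdot f'\,dx_1=O(\omega(\lambda)),$$
which proves \eqref{short}.

Let $N>N_1+1$. For $\lambda\ge1$, let $\ell(\lambda)\in(0,\infty]$ be the infimum of the $\ell$ with $G(\ell,\lambda)\ge N\omega(\lambda)$. Then $\ell(\lambda)\ge N/\|\beta\|_\infty$, and $G(\ell(\lambda),\lambda)=N\omega(\lambda)$ if $\ell(\lambda)$ is finite. The ratio $G(\lambda,\lambda)/\omega(\lambda)$ is unbounded, by \eqref{cut}. So subadditivity gives $\inf\ell(\lambda)/\lambda=0$. By nearly minimizing $\ell(\lambda)/\lambda$ on larger and larger intervals $[1,\lambda_1]$, we find a sequence $\lambda\to\infty$ with
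$$T:=\frac{\ell(\lambda)}\lambda\to0,\qquad\frac{\ell(\lambda)}\lambda\le2\,\frac{\ell(\lambda')}{\lambda'}\quad\text{for }1\le\lambda'\le\lambda .$$
For $1\le K\le\lambda$ we then have $\ell(\lambda)\le2K\ell(\lambda/K)$, and hence $G(\lambda T,\lambda/K)\le3KN\omega(\lambda)$. By \eqref{short}, $T\ge\tau$. So \eqref{H} holds with $\Omega=3N\omega(\lambda)$. Since $G(\lambda T,\lambda)=\Omega/3$, there is an arc which satisfies \eqref{arc}.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of the necessity in Theorem \ref{main}, and of Theorem \ref{main2}{\rm(ii)}]
Let $\mathcal K$ be the closure in $C^\infty_{\rm loc}$ of the set of compactly supported real fields which satisfy \eqref{Cstar}. It is a compact metric space. Let $R_1\ge1$, to be chosen later. Then $R=C_\beta R_1$, with $C_\beta$ independent of $R_1$, is a bound as in Section \ref{sec3} for all the coefficients
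$$a=\alpha+z\beta,\qquad\alpha\in\mathcal K,\quad|z_1|\le R_1,\quad|z_2|\le1 .$$

\textbf{Step 1. A uniform estimate.} In the three cases let $\X_m$ be $L^2$, $H^m$ and $H_{\rho,\theta}$ respectively, where $\rho>0$ will be chosen later. For $m\in\mathbb N$, let $\mathcal C_m$ be the set of $(\alpha,z_1)\in\mathcal K\times[-R_1,R_1]$ such that, with $a=\alpha+(z_1+i)\beta$,
\begin{equation}\label{Em}
\|u(t)\|\le m\Big(\|u(0)\|_{\X_m}+\int_0^t\|P_au(t')\|_{\X_m}dt'\Big),\qquad0\le t\le1,
\end{equation}
for every $u\in C^1([0,1];L^2)$ whose spectrum in $x$ is contained in a compact set. The sets $\mathcal C_m$ increase with $m$. By well-posedness, their union is $\mathcal K\times[-R_1,R_1]$.

Each $\mathcal C_m$ is closed. Indeed, $P_au(t')$ depends continuously on $(\alpha,z_1)$ in $L^2$, by dominated convergence. By Lemma \ref{mult} it stays bounded in $H^{m+1}$, or in $H_{2\rho,\theta}$. So it depends continuously on $(\alpha,z_1)$ in $\X_m$.

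Let $\mathcal K_m$ be the set of $\alpha\in\mathcal K$ for which $\{z_1:(\alpha,z_1)\notin\mathcal C_m\}$ has measure at most $e^{-R_1}$. These sets cover $\mathcal K$, and they are closed by Fatou's lemma. By Baire's theorem, some $\mathcal K_m$ has an interior point $\alpha_0$ with compact support. So there is $R_0\ge1$ such that $\alpha_0$ is supported in $\{|x|<R_0\}$, and every $\alpha\in\mathcal K$ which equals $\alpha_0$ on that ball belongs to $\mathcal K_m$.

\smallskip
\textbf{Step 2. A lower bound.} Take $\lambda,T,\Omega,\Gamma$ from Lemma \ref{select}. Let $\mathbf t_0$ be the initial tangent of $\Gamma$, and remove from $\Gamma$ the part where $|x\cdot\mathbf t_0|<R_0+3$. This part has length $O(R_0)$, and at most two arcs remain. We replace $\Gamma$ by the one with larger circulation. Then $\alpha=\alpha_0+\alpha_\Gamma$ belongs to $\mathcal K_m$. Lemma \ref{beam} gives $t\le T$ and a unit vector $g$ with spectrum in $B_1$ such that
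\begin{equation}\label{lower}
\langle S(t)g,g\rangle\ge\frac{c_0\Omega}{40R}-O\big(R_0+\Omega^{1/2}+\lambda^{-1/8}\Omega\big).
\end{equation}

\textbf{Step 3. An upper bound.} Consider the subharmonic function $\log\|U_z(t)g\|$ on the rectangle $|z_1|\le R_1$, $0\le z_2\le1$. It vanishes on the bottom side, and it is at most $CR\Omega$ everywhere by \eqref{coreest}. On the top side, outside a set of measure at most $e^{-R_1}$, we can apply \eqref{Em} to $u=U_z(\cdot)g$. Together with \eqref{error}, this bounds the function there by
$$\Xi=\log(2m),\qquad\Xi=\log(2m)+m\log(2\lambda),\qquad\Xi=\log(2m)+2\rho\lambda^{1/\theta}$$
in the three cases.

Seen from a point $iz_2$ with $z_2\le1/2$, the top side has harmonic measure at most $z_2$. The exceptional set has harmonic measure at most $Ce^{-R_1}z_2$, by comparison with the Poisson kernel of the strip. The vertical sides have harmonic measure at most $Ce^{-\pi R_1}z_2$, by separation of variables. The maximum principle and \eqref{deriv} give
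\begin{equation}\label{upper}
\langle S(t)g,g\rangle\le\Xi+Ce^{-R_1}R\,\Omega .
\end{equation}

\textbf{Step 4. Choice of the constants.} The constant $C$ in \eqref{upper} does not depend on $R$, and $R=C_\beta R_1$. So we can first fix $R_1$ such that $Ce^{-R_1}R\le c_0/(80R)$. Then \eqref{lower} and \eqref{upper} imply
\begin{equation}\label{contra}
\frac{c_0}{80R}\le\frac\Xi\Omega+O\Big(\frac{R_0}\Omega+\Omega^{-1/2}+\lambda^{-1/8}\Big),\qquad\text{where }\Omega\ge N\omega(\lambda).
\end{equation}
In the Gevrey case we choose $\rho<c_0N/(160R)$ before Step 1. Then \eqref{contra} fails as $\lambda\to\infty$. In the smooth case $m$, $R_0$ and the implied constant do not depend on $N$, so \eqref{contra} fails if we take first $N$ and then $\lambda$ large. This contradiction completes the proof.
\end{proof}

\section{Examples and final remarks}\label{sec6}
We compare the condition on $G$ with the conditions recalled in the Introduction.

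\begin{Ex}
Let $|\beta(x)|\le\varpi(|x|)$ with $\varpi$ non-increasing. On an arc with $|\Gamma|\kappa(\Gamma)\le1$, the coordinate along the initial tangent increases at a rate at least $\cos1>1/2$. Hence $G(\lambda)\le4\int_0^\lambda\varpi$. For $\varpi(s)=C\langle s\rangle^{-\sigma}$ we recover the three thresholds of \cite{KB}. Adding to $\beta$ the gradient of a bounded function changes $G$ only by a bounded amount.
\end{Ex}

\begin{Ex}
Let $\beta$ be any field of class $\B^\infty$ supported in a union of unit balls with centers $x_j$. Such a field need not decay. Each ball contributes a bounded amount to the integrals in \eqref{G}. If every ball of radius $\lambda$ contains $O(\log\lambda)$ of the centers, then \eqref{CP} is well posed in $H^\infty$ for every $\alpha$ and $b$.

Suppose instead that $|x_1|\ge4$ and $|x_{j+1}|\ge100|x_j|^2$, and that no line meets three of the balls $\{|x-x_j|\le2\}$. Then \eqref{CP} is well posed in $L^2$ for every $\alpha$ and $b$. To see this, suppose that an arc in \eqref{G} meets the unit balls with indices $j_1<j_2<j_3<j_4$. Its length is at least $|x_{j_4}|/2$, so its curvature is at most $1/(50|x_{j_3}|^2)$. The first three balls are met by a sub-arc of length at most $5|x_{j_3}|$. This sub-arc stays within distance $1$ of a line, which is impossible. So $G$ is bounded.
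\end{Ex}

\begin{Ex}
For $n\ge2$ the function $G$ is not controlled by $G_0$. In the plane, let
$$\beta(x)=\sum_{k\ge1}2^{-k}\zeta(|x|-4^k)\,\frac{x^\perp}{|x|},\qquad\zeta\in C_c^\infty(-1,1),\quad\zeta(0)=1 .$$
A line meets the $k$-th annulus in a set of length $O(2^k)$, and of length $O(1)$ for all but at most two values of $k$. Thus $G_0$ is bounded. On the other hand, an arc of the circle $|x|=4^k$ shows that $G(4^k)\ge2^k$.
\end{Ex}

We close with three questions which the paper does not settle. The first is to characterize the well-posedness of a single operator, with both $\alpha$ and $\beta$ given. The second is to extend the criterion to coefficients which depend on time, or which have unbounded real part as in \cite{AC}. The third is to remove the preliminary assumption in Theorem \ref{main2}(ii). We use that assumption only to ensure $\gamma<1/s_0$, so that Proposition \ref{core} is available in Section \ref{sec5}.

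\appendix
\section{Calculus for band-limited symbols}
We prove the statements of Section \ref{sec2}. Let $\Psi_0\in C_c^\infty((-1,1)^d)$ have integer translates with sum $1$. For a bounded function $f$ on $\R^d$, put $f_{(k)}=\Psi_0(D-k)f$. Then $\|f_{(k)}\|_\infty\le C\|f\|_\infty$. If some coordinate of $k$ has modulus at least $2$, we also have
\begin{equation}\label{pieces}
\|f_{(k)}\|_\infty\le C^{j+1}|k|^{-j}\|\nabla^jf\|_\infty,\qquad j\ge0 .
\end{equation}
Indeed, let $k_i$ be a coordinate of largest modulus. On the spectrum of $f_{(k)}$, the inverse of $\partial_i$ is the convolution with a function of $L^1$-norm at most $C/|k|$.

\begin{proof}[Proof of Lemma \ref{mult}]
Optimizing \eqref{pieces} in $j$ gives $\|f_{(k)}\|_\infty=O(e^{-c|k|^{1/s_0}})$. Multiplication by $f_{(k)}$ sends each unit cube of frequencies into a bounded number of cubes at distance at most $|k|+C$. So its norm on $H_{\rho,\theta}$ is $O(e^{\rho|k|^{1/\theta}}\|f_{(k)}\|_\infty)$. It remains to sum over $k$ and to take $f'=\sum_{|k|\le\lambda/2}f_{(k)}$. For $\B^\infty$ and $H^m$ the two factors are $O(|k|^{-\infty})$ and $O(\langle k\rangle^{|m|})$.
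\end{proof}

\begin{proof}[Proof of \eqref{calc}]
The first estimate follows from Bernstein's inequality and the Calder\'on--Vaillancourt theorem \cite[Section 18.6]{H}. Let $\varsigma$ be the symplectic form. The symbol $f\#g$ is the restriction to the diagonal of $e^{\frac{ih}2\varsigma(D_Z,D_{Z'})}f(Z)g(Z')$. Smooth Fourier multipliers act boundedly on bounded functions with spectrum in a fixed compact set, and this gives the second estimate. The multipliers for $[f,g]$ and for $i[f,g]-\{f,g\}$ are $h\varsigma$ and $h^3\varsigma$ times functions which are smooth uniformly in $h$. Since $\varsigma(D_Z,D_{Z'})f(Z)g(Z')$ is bilinear in the two gradients, the third estimate follows.
\end{proof}

Each term $e^{ik\cdot Z}f_k$ is the Weyl product of $e^{ik\cdot Z}$, whose quantization is unitary, with a translate of $f_k$. This gives $\|f^w\|\le C\|f\|_0$. The bound $\|f\|_2\le C\|f\|_\infty$ on $\mathcal E_\tau$ follows from $f=\sum_kf_{(k)}$, where only boundedly many terms are non-zero.

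\begin{proof}[Proof of Proposition \ref{conj}]
Let $f_k$ have spectrum in $[-1,1]^{2n}$. The formula for the Weyl product gives
$$[X,e^{ik\cdot Z}f_k]=e^{ik\cdot Z}\big(X_+\#f_k-f_k\#X_-\big)=e^{ik\cdot Z}\big((X_+-X_-)\#f_k+[X_-,f_k]\big),$$
where $X_\pm$ are the translates of $X$ by two opposite vectors of length $h|k|/2$. The gradient $\nabla_ZX$ is the convolution of $X$ with a fixed Schwartz function of mean zero, so $\|\nabla_ZX\|_\infty\le C[X]_\nu$. By \eqref{calc}, the commutator is therefore bounded by $Ch^\nu[X]_\nu(1+|k|^\nu)\|f_k\|_\infty$. Its spectrum lies within a bounded distance of $k$. Hence, for $0\le\rho'<\rho\le2$,
$$\|\ad_Xf\|_{\rho'}\le\frac{Ch^\nu[X]_\nu}{\rho-\rho'}\|f\|_\rho .$$
We apply this $j$ times with decrement $1/j$ and use $j^j\le e^jj!$. We obtain
$$\frac1{j!}\|\ad_X^jf\|_{\rho-1}\le\big(Ceh^\nu[X]_\nu\big)^j\|f\|_\rho ,$$
and it remains to sum a geometric series.
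\end{proof}

\begin{proof}[Proof of Lemma \ref{reg}]
(i) The kernel of $\Psi(D_Z)$ is a Schwartz function with integral $1$ whose other moments vanish. Taylor's formula gives $\nabla_Z^k(f-f^\flat)=O(\lambda^{-\infty})$, which is enough for $|\xi|\le4\lambda$. For $|\xi|\ge4\lambda$, the $Z$-distance to the support of $f$ is at least $\mu|\xi|/(2\lambda)$, and we use the rapid decay of the kernel.

(ii) Since $\lambda\tau\ge1$, we have $\|\nabla_Z^jf\|_\infty\le\lambda^C(C/\mu)^jj!^{s_0}$. By \eqref{pieces}, all but $3^{2n}$ of the pieces $f_{(k)}$ are $O(\lambda^Ce^{-c(\mu|k|)^\nu})$. Their total contribution to $\|f\|_2$ is $O(\lambda^{-\infty})$. The remaining pieces are bounded by $C_n\|f\|_\infty$.

(iii) Write $\zeta_i(\xi)=\int e^{iy\cdot\xi}\check\zeta_i(y)\,dy$, where $|\check\zeta_i(y)|\le Ce^{-c|y|^\nu}$. The Weyl symbol is
$$\iint\check\zeta_1(y)\,\check\zeta_2(y')\,e^{i(y+y')\cdot\xi/\lambda}f\Big(x+\frac{y-y'}{2\lambda}\Big)\,dy\,dy' .$$
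All the assertions follow from the mean value theorem and differentiation under the integral sign.
\end{proof}

\end{document}
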